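\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title[Gravothermal Instability of Isothermal Spheres]
{On the Gravothermal Instability of Isothermal Spheres for the Vlasov--Poisson--Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Antonov's entropy criterion decides the dynamical stability of a self-gravitating gas of hard spheres in a reflecting ball. Before the first minimum of the energy along Emden's branch, which lies at a density contrast of about $709$, the isothermal sphere is nonlinearly stable. Small perturbations, which need not be symmetric, then converge exponentially to a nearby equilibrium. At this minimum and beyond it the sphere is nonlinearly unstable. The growing modes of the linearization are non-oscillatory and spherically symmetric, and their number equals the number of turning points of the energy that have been passed.
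\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be the open ball of radius $R$ about the origin. It confines a gas whose particles attract each other by Newton's law, collide like hard spheres, and bounce elastically off the wall. We write $F(t,x,v)\ge0$ for the distribution function, $\rho_F=\int F\,dv$ for the density, extended by zero, and $\phi_F=-(4\pi|x|)^{-1}*\rho_F$ for the gravitational potential. The gas obeys the Vlasov--Poisson--Boltzmann system
\begin{equation}\label{VPB}
\begin{aligned}
\partial_tF+v\cdot\nabla_xF-\nabla\phi_F\cdot\nabla_vF&=Q(F,F)&&\text{in }\Omega\times\R^3,\\
F(t,x,v-2(v\cdot x)x/R^2)&=F(t,x,v)&&\text{on }\partial\Omega\times\R^3,\\
F(0)&=F_0 .
\end{aligned}
\end{equation}
The collision operator is the symmetric bilinear map $Q(F,G)=Q^+(F,G)-\frac12(\nu_FG+\nu_GF)$, where
$$
Q^+(F,G)=\kappa\int_{\R^3}\!\int_{S^2}|v-v_1|F(v')G(v_1')\,d\sigma\,dv_1,\qquad
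\nu_F=\kappa\int_{\R^3}|v-v_1|F(v_1)\,dv_1 .
$$
Here $\kappa>0$ is the cross section, $d\sigma$ is the normalized surface measure, and $v',v_1'=\frac12(v+v_1\pm|v-v_1|\sigma)$. The system conserves {\em mass}, {\em energy} and {\em angular momentum},
$$
{\sf M}=\iint F\,dx\,dv,\qquad {\sf E}=\frac12\iint(|v|^2+\phi_F)F\,dx\,dv,\qquad {\sf L}=\iint(x\times v)F\,dx\,dv .
$$
The {\em entropy} $\Phi=-\iint F\log F\,dx\,dv$ is produced at the rate
$$
\cP(F)=\frac\kappa4\int|v-v_1|\,(F'F_1'-FF_1)\log\frac{F'F_1'}{FF_1}\,d\sigma\,dv_1\,dv\,dx\ge0,
$$
with $F_1,F',F_1'$ the values of $F$ at $v_1,v',v_1'$.

The spherically symmetric Maxwellian equilibria are the {\em isothermal spheres}. In units in which the temperature and the central density are equal to one, they read
\begin{equation}\label{sphere}
F_*=\rho_*(x)\mu(v),\qquad \rho_*=e^{-\psi},\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},
\end{equation}
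where $\psi$ is the radial solution of Emden's equation $\Delta\psi=e^{-\psi}$ with $\psi(0)=0$. They form a branch with parameter $R\in(0,\infty)$, along which the {\em density contrast} $e^{\psi(R)}$ between center and wall increases. The scale invariant energy
$$
{\sf e}(R)=4\pi R\,{\sf E}(F_*)/{\sf M}(F_*)^2
$$
has a sequence of critical points $R_1<R_2<\dots$, called {\em turning points}. Numerically, $R_1\approx34.4$ and $e^{\psi(R_1)}\approx709$; we make no use of these values.

Antonov \cite{An62} discovered that at $R_1$ the isothermal sphere ceases to be a local maximum of the entropy for given mass and energy. Lynden-Bell and Wood \cite{LW68} argued that collisions then drive the gas away from equilibrium, and they named this the {\em gravothermal catastrophe}. The thermodynamic calculation was completed by Katz \cite{Ka78} and Padmanabhan \cite{Pa89}. That it predicts the actual dynamics is a basic premise in the theory of star clusters \cite{BT08}, and in that of self-interacting dark matter \cite{BSI02}, where hard sphere collisions are a standard model. The premise rests on formal arguments and computations for gas and Fokker--Planck models \cite{HS78,In80,IK80}, and on the linear analysis of a drift-diffusion model \cite{CRS02}. We know of no proof for a kinetic equation such as \eqref{VPB}. The stability theory for the Vlasov--Poisson--Boltzmann system deals mainly with repulsive forces, for instance on a torus \cite{Gu02} or with diffuse reflection \cite{CKL19}. For specular reflection, \cite{Gu10} treats the case without force and \cite{KL18} that of a small prescribed potential. Closest in spirit is the work of Esposito, Guo and Marra \cite{EGM10}, who relate stability to the free energy for a binary mixture on the line with a smooth interaction.

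Our approach comes from the paper \cite{PSSW13} of Pr\"uss, Shimizu, Simonett and Wilke on two-phase flows with phase transitions. There the negative entropy serves as a strict Lyapunov functional, and the dissipative variables are eliminated from the eigenvalue problem. What remains is a self-adjoint family $B_\lambda$ of operators on the interface, which is positive for large $\lambda$ and reduces to the constrained second variation at $\lambda=0$. Every direction in which the entropy can increase thus gives rise to a growing mode. For \eqref{VPB} the gravitational potential takes the place of the interface, and the symmetry of $B_\lambda$ comes from the reversal $v\mapsto-v$. The limit $\lambda\to0$ is computed by an ergodic theorem, as in the collisionless theory of Guo and Lin \cite{GL08}.

The nonlinear part of \cite{PSSW13} relies on maximal regularity, which is not available here. We use instead a modified entropy, built from test functions as in \cite{EGKM13,BCMT23}, and a pointwise bound in the spirit of Guo \cite{Gu10}. The change of variables on which Guo's method is based needs a differentiable flow, whereas the field of a bounded density is only log-Lipschitz. Lemma \ref{smoothing} removes this obstacle.

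The following conventions are in force throughout.

\step{a) Parameters.} The numbers $R,\kappa>0$ are arbitrary, and $F_*$ is given by \eqref{sphere}. Constants $c,C>0$ may depend on $R$ and $\kappa$. We put $\epsilon=|v|^2/2+\psi(x)$ and $\jv=(1+|v|^2)^{1/2}$.

\step{b) Norms.} The norm in $L_p$ is denoted by $|\cdot|_p$. The space $X$ consists of the functions on $\Omega\times\R^3$ with
$$|F|_X:=|wF|_\infty<\infty,\qquad w=(1+\epsilon)^{1/2}\exp(3\epsilon/4).$$

\step{c) Solutions.} A {\em solution} on an interval $I$ is a nonnegative $F\in L_{\infty,loc}(I;X)\cap C(I;L_1)$ which satisfies \eqref{VPB} weakly. The test functions are $C^1$ up to $\partial\Omega$, compactly supported in $(t,v)$, and satisfy the reflection law. A solution is {\em maximal} if it has no proper extension. An {\em equilibrium} is a stationary solution of the form $F=\exp(\alpha-\beta(|v|^2/2+\phi_F)+\omega\cdot(x\times v))$ with constants $\alpha,\beta,\omega$.

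\medskip
We shall prove that $F_*$ is nonlinearly stable if and only if $R<R_1$ (Theorems \ref{nonlinear} and \ref{critical}). For $R_k<R\le R_{k+1}$ there are exactly $k$ growing modes (Theorem \ref{linear}), and this linear result extends to Landau's collision operator. We construct solutions but do not prove that they are unique; the theorems hold for {\em every} solution with the given data. The later stages of the collapse are not studied here.

\section{Entropy and Isothermal Spheres}
This section contains a proof of the thermodynamic criterion of \cite{An62,LW68,Ka78} in the form needed later. The reduction in (c) and the function $Z$ go back to \cite{Pa89}.

\step{(a)} Let $H=L_2(\Omega\times\R^3;F_*\,dx\,dv)$, with inner product $(\cdot|\cdot)$ and norm $\|\cdot\|$. Functions of $x$ alone are regarded as elements of $H$. Define
$$Kh=-\phi_{F_*h},\qquad \cD=I-K .$$
The operator $K$ is compact and self-adjoint, and $(Kh|h)=\int_{\R^3}|\nabla\phi_{F_*h}|^2dx\ge0$. Since $\log F_*+\epsilon$ and $\phi_{F_*}-\psi$ are constant on $\Omega\times\R^3$, the state $F_*$ is a critical point of $\Phi-{\sf E}+\alpha{\sf M}$ for a suitable $\alpha$. The second derivative of this functional in the direction $F_*h$ is $-(\cD h|h)$. The linearized constraints on ${\sf M},{\sf E},{\sf L}$ say that $h$ is orthogonal to the five-dimensional space
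$$N=\operatorname{span}\{1,\ \epsilon,\ (x\times v)_1,\ (x\times v)_2,\ (x\times v)_3\}.$$
Let $\Pi$ be the orthogonal projection onto $N$. We have to compute the {\em index} $m(R)$, that is, the maximal dimension of a subspace of $N^\perp$ on which $(\cD h|h)$ is negative definite.

\step{(b)} On functions $n(r)Y_l(x/r)$, where $r=|x|$ and $Y_l$ is a spherical harmonic of degree $l$, the operator $K$ acts as
$$K_ln(r)=\frac1{2l+1}\int_0^R\frac{\min(r,s)^l}{\max(r,s)^{l+1}}\,n(s)\rho_*(s)s^2\,ds .$$
These kernels are positive and decrease with $l$. Differentiate the Newtonian potential of $\rho_*1_\Omega$ with respect to $x_1$. As $\rho_*'=-\rho_*\psi'$, and as the density jumps at the wall, the result is
$$\psi'=K_1\psi'+\rho_*(R)\,r/3 .$$
From $0<\rho_*\le1$ we get $0<\psi'\le r/3$, so that $K_l\psi'\le(1-\rho_*(R))\psi'$ for all $l\ge1$. Schur's test gives
\begin{equation}\label{nonradial}
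\|Kn\|\le(1-\rho_*(R))\|n\|\qquad\text{if $n=n(x)$ has vanishing spherical means.}
\end{equation}

\step{(c)} Put $M(r)=r^2\psi'(r)=\int_0^r\rho_*s^2ds$. Milne's variables $u=r^3\rho_*/M$ and $y=M/r$ satisfy
\begin{equation}\label{milne}
ru'=u(3-u-y),\qquad ry'=y(u-1),\qquad (u,y)(0+)=(3,0).
\end{equation}
Integration by parts yields
\begin{equation}\label{integrals}
\int_0^Rr^3\rho_*\psi'\,dr=M(3-u),\qquad\int_0^RM\psi'\,dr=M(6-2u-y),
\end{equation}
where the right-hand sides are evaluated at $R$. Hence ${\sf M}(F_*)=4\pi M$ and ${\sf E}(F_*)=4\pi M(u-\frac32)$, and therefore
$$
{\sf e}=\frac{u-3/2}{y},\qquad R\,{\sf e}'=-\frac Z{2y},\qquad Z:=4u^2+2uy-11u+3 .
$$
So the turning points are the zeros of $Z$, and $Z(0+)=6$. At a zero of $Z$ we have $u\neq1$, for otherwise $(u,y)$ would be the rest point $(1,2)$ of \eqref{milne}. Differentiating $Z$ and then eliminating $y$, we find
\begin{equation}\label{transversal}
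\frac{RZ'}{u-1}=\frac{10u^2-12u+9}{2u}>0\qquad\text{whenever }Z=0.
\end{equation}
Thus all zeros are simple. There are infinitely many of them. Indeed, $p=\log(uy)$, as a function of $\log r$, solves the damped oscillator equation $\ddot p+\dot p+e^p-2=0$. Hence $(u,y)$ spirals into the focus $(1,2)$, where $Z$ vanishes and has a nonzero gradient.

Now decompose $h\in N^\perp$ orthogonally as
$$h=n_0(r)+\vartheta_0(|v|^2-3)/2+n_1(x)+h^\perp .$$
Here $\vartheta_0$ is a constant, $n_1$ has vanishing spherical means, and $h^\perp$ is orthogonal to $|v|^2$ and to all functions of $x$. The form $(\cD h|h)$ splits accordingly, and it is positive definite on the last two components by \eqref{nonradial}. Let $z(r)=\int_0^rn_0\rho_*s^2ds$. The constraints $(h|1)=(h|\epsilon)=0$ become $z(R)=0$ and $\frac32M(R)\vartheta_0=\int_0^Rz\psi'dr$. Up to the factor $4\pi$, the contribution of the first two components is then
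\begin{equation}\label{radial}
\int_0^R\Big(\frac{z'^2}{r^2\rho_*}-\frac{z^2}{r^2}\Big)dr+\frac2{3M(R)}\Big(\int_0^Rz\psi'\,dr\Big)^2,
\end{equation}
where $z'/r\in L_2(0,R)$ and $z(0)=z(R)=0$. After rescaling to $(0,1)$, both this form and its first integral are compact perturbations of a coercive form and depend continuously on $R$. So the index of either one is locally constant wherever that form is nondegenerate.

The first integral belongs to the operator $\cJ z=-(z'/r^2\rho_*)'-z/r^2$. With $z_0=r^3\rho_*-M=M(u-1)$ one checks that
$$\cJ z_0=0,\qquad \cJ M=-\psi',\qquad \int_0^Rz_0\psi'\,dr=M(u+y-3).$$
The indicial exponents of $\cJ$ at the origin are $0$ and $3$, so every solution of $\cJ z=0$ with $z(0)=0$ is a multiple of $z_0$. Consequently, the null vectors of \eqref{radial} are the functions $\alpha M+\beta z_0$ with
$$\alpha+\beta(u-1)=0,\qquad \tfrac32\alpha=\alpha(6-2u-y)+\beta(u+y-3).$$
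The determinant of this system is $Z/2$. Hence \eqref{radial} is degenerate exactly at the turning points.

Near a turning point we have $u(R)\ne1$. There the Dirichlet problem for $\cJ$ is invertible and has a constant index $j$, and $\cJ^{-1}\psi'=-M+z_0/(u(R)-1)$. The Schur complement for the rank one term in \eqref{radial} is
$$1+\frac2{3M(R)}\int_0^R\psi'\,\cJ^{-1}\psi'\,dr=\frac Z{3(u-1)} .$$
The index of \eqref{radial} equals $j$ if this number is positive, and $j-1$ otherwise. By \eqref{transversal} it increases by one as $R$ passes a turning point. Finally, $m(R)=0$ for small $R$, because $\|K\|\le R^2/2$.

\step{(d)} We record the outcome of these computations.

\begin{prop}\label{index}
The turning points form a sequence $R_k\to\infty$, and ${\sf e}$ has a strict local minimum at $R_1$. The form $(\cD h|h)$ on $N^\perp$ has the following properties.
\begin{itemize}
\item[(i)] It is degenerate if and only if $R$ is a turning point.
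\item[(ii)] It is positive definite for $R<R_1$, and $m(R_1)=0$.
\item[(iii)] For $R_k<R\le R_{k+1}$ we have $m(R)=k$. The index is the same on the subspace of spherically symmetric functions.
\end{itemize}
\end{prop}

\section{Local Existence and Pointwise Bounds}
\subsection{Transport and Averaging}\label{transport}
Let $I$ be a compact interval, $E\in L_\infty(I;W^1_p(\Omega))^3$ with $p>3$, and $D_t=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. Equations for $D_t$ are understood weakly, with the test functions from c), so that they include the reflection law. We use two known results.

\step{Traces \cite{Mi00}.} Let $D_tG=S$, where $G$ and $S$ are bounded on bounded sets. Then $G\in C(I;L_{1,loc})$, and $G$ has a locally bounded trace on the wall, for which Green's formula and the reflection law hold. Moreover, $D_t\beta(G)=\beta'(G)S$ for all $\beta\in C^1(\R)$. For bounded $S$ and bounded initial values there is exactly one bounded solution.

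\step{Velocity averages \cite{DL89}.} If $(\partial_t+v\cdot\nabla_x)\Theta=g_0+\dv_vg_1$ in $\R^7$ and $\varphi\in C_c^\infty(\R^3)$, then
\begin{equation}\label{average}
\Big|\int\Theta\,\varphi\,dv\Big|_{H^{1/4}(\R^4)}\le C_\varphi\big(|\Theta|_2+|g_0|_2+|g_1|_2\big).
\end{equation}

The first result implies a comparison principle for bounded solutions of $D_tG+\tilde\nu G=S$, where $0\le\tilde\nu\le C\jv$. To see this, test the inequality for the positive part of a difference with $\jv^{-6}$ and apply Gronwall's lemma. Truncation of $\tilde\nu$ and iteration then give unique solvability for bounded data. In particular, if $\tilde\nu\ge\nu_0\ge0$ and $|S|\le k_1\tilde\nu+k_2(t)$ with a constant $k_1$, then
\begin{equation}\label{max}
|G(t)|_\infty\le e^{-\nu_0(t-s)}|G(s)|_\infty+k_1+\int_s^tk_2(\tau)\,d\tau,\qquad s\le t .
\end{equation}

\subsection{Local Existence}
Conservation of energy in a collision gives $\jv\le\langle v'\rangle+\langle v_1'\rangle$ and
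$$\frac{w(v)}{w(v')w(v_1')}\le Ce^{-3|v_1|^2/8}\Big(\frac1{|v'|}+\frac1{|v_1'|}\Big).$$
By Newton's theorem, the mean of $1/|v'|$ over $\sigma$ is at most $2/|v-v_1|$, and the same holds for $1/|v_1'|$. This proves the first of the estimates
\begin{equation}\label{gain}
|Q^+(F,f)|_X\le C|F|_X|f|_X,\qquad |Q^+(F,f)(v)|\le C|F|_X\int\frac{|f(v')|}{|v-v'|}\,dv' .
\end{equation}
The second one follows from Carleman's representation \cite{Vi02}, in which $f(v')/|v-v'|$ is multiplied by the integral of $F$ over a plane.

Let $F$ be a solution and $F_\infty$ an equilibrium, possibly $F_*$ itself. From now on
$$E=-\nabla\phi_F,\qquad E'=E+\nabla\psi,\qquad f=F-F_\infty .$$
The function $G=wf$ satisfies
\begin{equation}\label{G}
\begin{aligned}
&D_tG+\tilde\nu G=S,\qquad\tilde\nu=\nu_F-D_t\log w,\\
&S=w\big[Q^+(F+F_\infty,f)-\nu_fF_\infty+\nabla\phi_f\cdot\nabla_vF_\infty\big].
\end{aligned}
\end{equation}
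We mostly work under the hypothesis that, for a small $\delta>0$,
\begin{equation}\label{small}
\sup_{t\in I}|F(t)-F_*|_X\le\delta,\qquad|F_\infty-F_*|_X+|\nabla_v(F_\infty-F_*)|_X\le\delta .
\end{equation}
Since $D_t\epsilon=E'\cdot v$, we have $|D_t\log w|\le2|E'||v|$. If $|F-F_*|_\infty$ is small, then $F\ge F_*/2$ for $|v|\le1$, and so $\nu_F\ge c\jv$. Hence there is $\nu_0>0$ such that
\begin{equation}\label{damping}
\tilde\nu\ge\nu_0\jv\qquad\text{whenever $|F-F_*|_\infty$ and $|E'|_\infty$ are small.}
\end{equation}
This is the case under \eqref{small}, and then \eqref{gain} also gives $|S|\le C|f|_X$.

\begin{prop}\label{local}
Every solution conserves ${\sf M}$, ${\sf E}$ and ${\sf L}$. There are $\delta_0,t_0>0$ with the following properties.
\begin{itemize}
\item[(i)] If $F_0\ge0$ and $|F_0-F_*|_X\le\delta_0$, then \eqref{VPB} has a solution on $[0,t_0]$.
\item[(ii)] Let $F$ be a maximal solution with $|F_0-F_*|_X<\delta\le\delta_0$. Either $F$ is global and $|F(t)-F_*|_X\le\delta$ for all $t$, or there is an {\em exit time} $t_*$ such that this bound holds on $[0,t_*]$, with equality at $t_*$.
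\end{itemize}
\end{prop}

\begin{proof}
For the conservation laws we test with $1$, $|v|^2$ and $x\times v$. We use that $\int\rho_F\,x\times\nabla\phi_F\,dx=0$, and that $\partial_t\rho_F+\dv\int vF\,dv=0$ in all of $\R^3$.

(i) Let $\cC$ be the set of all $F\ge0$ on $(0,t_0)\times\Omega\times\R^3$ such that $w|F-F_*|\le2\delta_0$ and
$$(\partial_t+v\cdot\nabla_x)F=g_0+\dv_vg_1\quad\text{in the interior},\qquad|g_0|_2+|g_1|_2\le C_1 .$$
It is convex and weakly compact in $L_2$. Given $F\in\cC$, form $E,\tilde\nu,S$ with $F_\infty=F_*$, and solve $D_t\tilde G+\tilde\nu\tilde G=S$ with $\tilde G(0)=w(F_0-F_*)$. Then $\tilde F=F_*+\tilde G/w$ satisfies
$$D_t\tilde F+\nu_F\tilde F=Q^+(F,F),\qquad\tilde F(0)=F_0,$$
so $\tilde F\ge0$. By \eqref{max} we have $|\tilde G|\le\delta_0+C\delta_0t_0$. Thus $\tilde F\in\cC$ if $t_0$ is small and $C_1$ is large.

Suppose $F_n\to F$ weakly in $\cC$. By \eqref{average} and the uniform bound in $X$, all velocity averages converge strongly. Hence $\nabla\phi_{F_n}$ and $\nu_{F_n}$ converge in $L_{2,loc}$, and $F_n(v)F_n(v_1)\to F(v)F(v_1)$ weakly. It follows that $Q^+(F_n,F_n)\to Q^+(F,F)$ weakly. Uniqueness for the linear problem shows that $F\mapsto\tilde F$ is weakly continuous, and the Schauder--Tychonoff theorem provides a fixed point.

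(ii) The function $|F(t)-F_*|_X$ is lower semicontinuous, because $F$ is continuous in $L_1$. Suppose that it is at most $\delta_0$ at time $s$. Since $D_t(F-F_*)$ is bounded, $|F(t)-F_*|_\infty$ remains small for $t$ slightly larger than $s$. So does $|E'(t)|_\infty$, which is continuous in $t$. Now \eqref{damping}, \eqref{gain} and \eqref{max} give
$$|F(t)-F_*|_X\le|F(s)-F_*|_X+C(F)(t-s)$$
for these $t$. The norm therefore cannot jump upwards, and the assertion follows from (i).
\end{proof}

\subsection{Trajectories}\label{trajectories}
Assume \eqref{small}, and extend $E'$ by zero for $t\notin I$. Since $|\rho_F-\rho_*|\le C\delta$ in $\Omega$, the field $E'$ is bounded and log-Lipschitz with constant $C\delta$. Hence
\begin{equation}\label{loglip}
|E(t,x)-E(t,x')|\le C(1+\delta|\log r|)(|x-x'|+r),\qquad0<r<1/2 .
\end{equation}
Let $Y(s)=Y(s;t,x,v)$ solve $\ddot Y=E(s,Y)$ with $(Y,\dot Y)(t)=(x,v)$, and with reflection at the wall. Between reflections it is unique by Osgood's criterion. Grazing is detected by
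$$
q(x,v)=2\epsilon-\frac{|x\times v|^2}{R^2}-2\psi(R)
=v_r^2+\Big(1-\frac{|x|^2}{R^2}\Big)|v_\perp|^2-2(\psi(R)-\psi(x)),
$$
where $v_r$ and $v_\perp$ are the radial and tangential parts of $v$. Reflections change neither $\epsilon$ nor $q$, and between reflections $|\dot\epsilon|+|\dot q|\le C\delta|\dot Y|$.

Fix $\gamma\in(0,1)$, and let $\delta$ be small in dependence on $\gamma$. We consider trajectories which start with $|v|\le3/\gamma$ and $|q|\ge\gamma/2$, for $|s-t|\le2/\gamma$. Along them $|\dot Y|\le C_\gamma$ and $|q|\ge\gamma/4$. As $|q-v_r^2|\le C_\gamma(R-|x|)$, their radial speed is at least $c_\gamma$ in a layer of width $c_\gamma$ at the wall. Each visit to this layer thus consists of a monotone approach, one reflection and a monotone retreat. So these trajectories are well defined, they have at most $C_\gamma$ reflections, and
\begin{equation}\label{layer}
\operatorname{meas}\{s:\ |Y(s)|>R-\ell\}\le C_\gamma\ell,\qquad\ell>0 .
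\end{equation}

Let two of them, $Y$ and $Y'$, start from $(t,x,v)$ and $(t',x',v)$, where $r=|t-t'|+|x-x'|$ is small. Put $\Delta=r+|Y-Y'|+|\dot Y-\dot Y'|$. As long as neither is reflected, \eqref{loglip} gives $|\dot\Delta|\le C(1+\delta|\log r|)\Delta$. Suppose that one of them reaches the wall when $\Delta$ has a small value $\Delta_0$. The other one is then within $\Delta_0$ of the wall and approaches it with speed at least $c_\gamma$, so it is reflected within time $C_\gamma\Delta_0$. Velocities and accelerations are bounded, and the reflection law is smooth. Hence $|Y-Y'|\le C_\gamma\Delta_0$ in the meantime, and $\Delta\le C_\gamma\Delta_0$ just afterwards. The same reasoning applies to a reflection between $t$ and $t'$. Altogether we obtain
\begin{equation}\label{hoelder}
|Y(s)-Y'(s)|\le C_\gamma\,r^{1-C\delta/\gamma}.
\end{equation}

Mollifying $E'$ and passing to the limit by the same argument, we see that the flow along these trajectories preserves $dx\,dv$. Furthermore, \eqref{G} holds as an ordinary differential equation along almost all of them. Indeed, multiply $G$ by a smooth function of $(\epsilon,q)$ which equals one along these trajectories and vanishes for large $\epsilon$ and for small $|q|$. The data of the resulting transport problem are carried by trajectories of the same kind, with a smaller $\gamma$. Integration along them gives a weak solution, since the flow preserves the measure, and by Section \ref{transport} there is no other.

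Choose a smooth function $0\le\chi(x,v)\le1$ which equals one on $\{|v|\le1/\gamma,\ |q|\ge2\gamma\}$ and vanishes outside $\{|v|\le2/\gamma,\ |q|\ge\gamma\}$. Choose also $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$. For functions $a$ on $\R\times\Omega$ we define
$$
\cM a(t,x)=\int_{\R^3}\chi(x,v)\int_{t-1/\gamma}^t(\zeta a)\big(s,Y(s;t,x,v)\big)\,ds\,dv .
$$
This operator is positive and bounded on $L_\infty$.

\begin{lem}\label{smoothing}
Let $\cM_1,\dots,\cM_{40}$ be operators of this form, each with its own $\gamma,\chi,\zeta$. If $\delta$ is small enough, then $\cT=\cM_1\cdots\cM_{40}$ is bounded from $L_2(\R\times\Omega)$ to $L_\infty(\R\times\Omega)$, with a bound independent of $F$.
\end{lem}

\begin{proof}
Let $\cM$ be one of the factors and $b\in L_2(\R\times\Omega)$. Define $\Theta$ on $\R\times\Omega\times\R^3$ by
$$
\int\Theta\varphi=\int b(t,x)\chi(x,v)\int_{t-1/\gamma}^t\varphi(s,Y(s),\dot Y(s))\,ds\,dv\,dx\,dt .
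$$
Invariance of the measure gives $|\Theta|_2\le C|b|_2$, and $\Theta$ has bounded support in $v$. Let $\varphi\in C_c^\infty(\R\times\Omega\times\R^3)$ and insert $D_t\varphi$. The inner integral becomes the difference of the values of $\varphi$ at the two end points. Therefore $|D_t\Theta|_2\le C|b|_2$ in the interior. Since $E\cdot\nabla_v\Theta=\dv_v(E\Theta)$, we may apply \eqref{average} to $\zeta\Theta$. It shows that $\cM^*b=\int\zeta\Theta\,dv$ is bounded in $H^{1/4}(\R^4)$ by $C|b|_2$.

By duality, $\cM$ maps $H^{-1/4}(\R^4)$ into $L_2$. This space contains $L_{16/9}$, so interpolation with $L_\infty$ shows that $\cM$ maps $L_p$ into $L_{9p/8}$ for all $p\ge2$. Consequently,
$$|\cT a|_p\le C|a|_{H^{-1/4}},\qquad p=2(9/8)^{39}>112 .$$
On the other hand, let $\delta$ be so small that the exponent in \eqref{hoelder} is at least $\beta=2^{-1/40}$ for every factor. Then each factor maps $C^\alpha$ into $C^{\alpha\beta}$ for $0<\alpha\le1$, and thus
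$$|\cT a|_{C^{1/2}}\le C|a|_{W^1_\infty}.$$

Now extend $a\in L_2$ by zero to $\R^4$, and let $a=\sum_{j\ge0}a_j$ be its Littlewood--Paley decomposition. We have $|a_j|_{H^{-1/4}}\le C2^{-j/4}|a|_2$ and $|a_j|_{W^1_\infty}\le C2^{3j}|a|_2$. Comparing a function $b$ on $\R\times\Omega$ with its means over balls of radius $r\le1$, we get
$$|b|_\infty\le C\big(r^{1/2}|b|_{C^{1/2}}+r^{-4/p}|b|_p\big).$$
With $r=2^{-7j}$ this yields $|\cT a_j|_\infty\le C(2^{-j/2}+2^{(28/p-1/4)j})|a|_2$, which is summable in $j$.
\end{proof}

\subsection{Pointwise Bounds}
Near $F_*$, the norm of $X$ is controlled by that of $L_1$.

\begin{prop}\label{pointwise}
There are $\delta_1,\lambda_0,C>0$ such that the following holds. If \eqref{small} is valid on $I=[0,t_1]$ with $\delta\le\delta_1$, and if $0\le\lambda\le\lambda_0$, then
$$\sup_{t\in I}e^{\lambda t}|f(t)|_X\le C\Big(|f(0)|_X+\sup_{t\in I}e^{\lambda t}|f(t)|_1\Big).$$
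\end{prop}

\begin{proof}
Put $a(t,x)=\int|f|\,dv$. For each $\eta>0$ we have
\begin{equation}\label{S}
|S(t,x,v)|\le\eta\jv|f(t)|_X+C_\eta\big(a(t,x)+|f(t)|_1\big).
\end{equation}
For $|v|\ge C/\eta$ this follows from $|S|\le C|f|_X$. For the remaining $v$ the weight $w$ is bounded, and we use the second estimate in \eqref{gain}. In the integrals for $Q^+$, $\nu_f$ and $\nabla\phi_f$ we truncate the kernels $|v-v'|^{-1}$, $|v-v_1|$ and $|x-x'|^{-2}$ at a large height. The errors are small multiples of $|f|_X$, and the truncated integrals are bounded in terms of $a$ and $|f|_1$.

Let $I'=[t-\tau,t]\subset I$, with $\tau$ to be chosen, and set ${\sf G}=\sup_{I'}|f|_X$ and ${\sf H}=\sup_{I'}|f|_1$. By \eqref{max}, \eqref{damping} and \eqref{S} there are constants $\tau_0$ and $C_0$ such that, for $\tau\ge\tau_0$,
\begin{equation}\label{first}
|f(t)|_X\le\tfrac14{\sf G}+C_0{\sf H}+C_0|a|_{L_\infty((t-\tau_0,t)\times\Omega)} .
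\end{equation}
We claim that for each $\eta>0$ there are $\gamma,\zeta,C$ such that, for small $\delta$,
\begin{equation}\label{second}
a\le\eta{\sf G}+C{\sf H}+C\cM(1_{I'}a)\qquad\text{a.e.\ on }(t-\tau+1/\gamma,t)\times\Omega .
\end{equation}
To prove this, split $a=\int(1-\chi)|f|\,dv+\int\chi|G|w^{-1}dv$. For fixed $x$ and $v_\perp$, the set of $v_r$ with $|q|\le2\gamma$ has measure at most $4\sqrt\gamma$. So the first integral is at most $C\sqrt\gamma\,{\sf G}$. In the second one we integrate \eqref{G} along the trajectory for the time $1/\gamma$ and use \eqref{S} with a number $\eta'$. This gives
$$|G|\le(e^{-\nu_0/\gamma}+\eta'/\nu_0){\sf G}+C_{\eta'}\Big({\sf H}+\int a(s,Y(s))\,ds\Big).$$
If $\zeta=1$ on $\{|x|\le R-\ell\}$, then by \eqref{layer} the last integral changes by at most $C_\gamma\ell\,{\sf G}$ when $a$ is replaced by $\zeta a$. Choosing first $\eta'$ and $\gamma$, and then $\ell$, we obtain \eqref{second}.

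We apply \eqref{second} forty times in succession. At each stage we choose $\eta$ small in relation to the constants and operator norms of the preceding stages. With $\tau=\tau_0+\sum_i1/\gamma_i$, the result is
$$a\le\frac{\sf G}{8C_0}+C{\sf H}+C\cM_1\cdots\cM_{40}(1_{I'}a)\qquad\text{a.e.\ on }(t-\tau_0,t)\times\Omega .$$
By Lemma \ref{smoothing} the last term is at most $C|1_{I'}a|_2\le C({\sf GH})^{1/2}$. Now \eqref{first} and Young's inequality show that $|f(t)|_X\le\frac12{\sf G}+C{\sf H}$ for $t\ge\tau$. For $t\le\tau$ we have $|f(t)|_X\le C|f(0)|_X$, by \eqref{max} and Gronwall's lemma. The assertion follows if $e^{\lambda_0\tau}\le3/2$.
\end{proof}

\section{Linear Stability of Isothermal Spheres}
\step{1.} In this section $H$ is a complex Hilbert space. Substituting $F=F_*(1+h)$ in \eqref{VPB} and dropping the quadratic terms, we arrive at
$$\partial_th+A\cD h=0,\qquad A=T+L,$$
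where
$$T=v\cdot\nabla_x-\nabla\psi\cdot\nabla_v,\qquad Lh=-2F_*^{-1}Q(F_*,F_*h).$$
Let $P$ be the orthogonal projection onto the functions which, for each $x$, are linear combinations of $1$, $v$ and $|v|^2$. It is classical \cite{CIP94} that $L$ is self-adjoint, that $L-\nu_{F_*}$ is bounded, and that
\begin{equation}\label{gap}
LP=0,\qquad(Lh|h)\ge c\|\jv^{1/2}(I-P)h\|^2 .
\end{equation}

For $E'=0$ the trajectories of Section \ref{trajectories} exist for all times, off the null set $\{q=0\}$. They define a unitary group in $H$, and $T$ is its skew-adjoint generator. Let $\cV$ be the space of polynomials in $v$ of degree at most three, with coefficients in $H^1(\Omega)$, whose traces satisfy the reflection law. It carries the $H^1$-norm of the coefficients. Its elements are absolutely continuous along almost every trajectory, so $\cV\subset\dom T$. Note that $N\subset\cV$, and that $K$ is bounded from $H$ to $\cV$.

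The energy shells $\{j\le\epsilon<j+1\}$ reduce $T$, and on the $j$-th shell $\nu_{F_*}$ is comparable to $(1+j)^{1/2}$. Hence the operators $\pm T+\nu_{F_*}$ are invertible on the domain $\dom T\cap\dom L$, and they are adjoint to each other. We give $A$ this domain. With the reversal $({\sf R}h)(x,v)=h(x,-v)$ we then have the following properties.
\begin{itemize}
\item[(A1)] $A$ is $m$-accretive, commutes with rotations, and $A^*={\sf R}A{\sf R}$.
\item[(A2)] $A=T+L$ and $A^*=-T+L$ are bounded from $\cV$ to $H$.
\item[(A3)] ${\rm Re}\,(Ag|g)=0$ implies $g=Pg$.
\end{itemize}

\step{2.} Collisions damp only $(I-P)g$. The next lemma describes how transport passes this damping on to the moments
$$Pg=n(x)+b(x)\cdot v+\vartheta(x)(|v|^2-3)/2 .$$
A bar denotes the mean value over $\Omega$. Let $b^\circ$ be the part of $b$ which is $L_2(\Omega)$-orthogonal to the rotations $\omega\times x$, and let $\tilde n=n-\bar\vartheta\psi$. Define
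$$d_0=\|(I-P)g\|,\quad d_1=|\vartheta-\bar\vartheta|_2,\quad d_2=|b^\circ|_2,\quad d_3=|\tilde n-\bar{\tilde n}|_2,\quad d=\|(I-\Pi)g\| .$$
Each $d_k$ is a continuous seminorm of $g$ which vanishes on $N$. Conversely, the distance from $g$ to $\bar{\tilde n}+\bar\vartheta(\epsilon-\frac32)+(b-b^\circ)\cdot v\in N$ is at most $C\sum_kd_k$. Thus $d$ is equivalent to $\sum_kd_k$.

\begin{lem}\label{moments}
There are real linear operators $J_1,J_2,J_3$ such that $J_k$ and its adjoint $J_k^*$ in $H$ map $H$ into $\cV$, $KJ_k=0$, and
$$
|J_kg|_\cV\le Cd_k,\qquad|J_k^*g|_\cV\le C\sum_{j<k}d_j,\qquad
{\rm Re}\,(g|TJ_kg)\ge d_k^2-Cd_k\sum_{j<k}d_j .
$$
\end{lem}

\begin{proof}
It suffices to consider real $g$. Let $p_1,p_3\in H^2(\Omega)$ have mean zero and solve the homogeneous Neumann problems for $\Delta p_1=\vartheta-\bar\vartheta$ and $\Delta p_3=\tilde n-\bar{\tilde n}$. Write $D(U)$ for the symmetric gradient, and let $U$ be the solution, orthogonal to the rotations, of
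$$-\dv D(U)=b^\circ\ \text{ in }\Omega,\qquad U\cdot x=0,\quad x\times D(U)x=0\ \text{ on }\partial\Omega .$$
It exists by Korn's inequality, and $|U|_{H^2}\le Cd_2$; see \cite[Section 2]{BCMT23}. We put
$$
J_1g=\frac{(|v|^2-5)\,v\cdot\nabla p_1}{\rho_*},\qquad
J_2g=-\frac{(v\otimes v-I):D(U)}{\rho_*},\qquad
J_3g=\frac{v\cdot\nabla p_3}{\rho_*}.
$$
The boundary conditions ensure that $J_kg\in\cV$, and the first estimate is clear. Moreover $\int J_kg\,\mu\,dv=0$, whence $KJ_k=0$.

For moments in $C_c^\infty(\Omega)$ we have
$$TPg=v\cdot(\nabla n-\vartheta\nabla\psi)+v\otimes v:D(b)-b\cdot\nabla\psi+\tfrac12(|v|^2-3)\,v\cdot\nabla\vartheta .$$
We keep the test functions $J_kg$ fixed, evaluate the Gaussian integrals, and move the derivatives back onto $p_1,U,p_3$. The resulting identities extend by density to all moments in $L_2$, and they read
\begin{align*}
(Pg|TJ_1g)&=5\int_\Omega\vartheta\,\Delta p_1\,dx=5d_1^2,\\
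(Pg|TJ_2g)&=-2\int_\Omega b\cdot\dv D(U)\,dx=2d_2^2,\\
(Pg|TJ_3g)&=\int_\Omega\big[(n+\vartheta)\Delta p_3+\vartheta\nabla\psi\cdot\nabla p_3\big]dx=d_3^2+O(d_1d_3).
\end{align*}
As $|((I-P)g|TJ_kg)|\le Cd_0d_k$, the third estimate follows.

To compute the adjoints, let $\nabla\pi_1$ and $\nabla\pi_3$, with $\bar\pi_1=\bar\pi_3=0$, be the gradient parts in the Helmholtz decompositions of $\int(|v|^2-5)v\,g\mu\,dv$ and of $b$. The first of these fields depends only on $(I-P)g$, and rotations have no gradient part. So $|\pi_1|_{H^1}\le Cd_0$ and $|\pi_3|_{H^1}\le Cd_2$. Next let $\Sigma=\int(v\otimes v-I)g\mu\,dv$. Let $W\in H^1$ be tangent to the wall, orthogonal to the rotations, and such that
$$\int_\Omega D(W):D(W')\,dx=\int_\Omega\Sigma:D(W')\,dx\qquad\text{for all tangent }W'\in H^1 .$$
Since $\int_\Omega\dv W'dx=0$, we may replace $\Sigma$ by $\Sigma-\bar\vartheta I$. As $|\Sigma-\vartheta I|_2\le Cd_0$, Korn's inequality gives $|W|_{H^1}\le C(d_0+d_1)$. Integration by parts now shows that
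$$
J_1^*g=-\frac{\pi_1(|v|^2-3)}{3\rho_*},\qquad J_2^*g=-\frac{W\cdot v}{\rho_*},\qquad
J_3^*g=\frac{\overline{\pi_3\psi}\,(|v|^2-3)-3\pi_3}{3\rho_*}.
$$
These functions belong to $\cV$ and satisfy the second estimate.
\end{proof}

\step{3.} Suppose that $g=Pg\in\dom A$, and that for some $\lambda\in\mathbb C$
$$(Ag|J_kg)=-\lambda(g|J_kg),\qquad k=1,2,3 .$$
By (A2) the left-hand side equals $-(g|TJ_kg)$. If $d_j=0$ for all $j<k$, then $J_k^*g=0$, so the right-hand side vanishes, and Lemma \ref{moments} gives $d_k=0$. By induction, $g\in N$.

This has two consequences. With $\lambda=0$ and (A3) we get $\ker A=N$, and then $\ker A^*=N$ by (A1). Secondly, let $\lambda h+A\cD h=0$ and $h=Ph$. The argument applies to $g=\cD h$, because $(Kh|J_kg)=0$, and it gives $\lambda h=-Ag=0$. Thus
\begin{equation}\label{undamped}
\lambda h+A\cD h=0,\quad\lambda\neq0,\quad h=Ph\qquad\Longrightarrow\qquad h=0 .
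\end{equation}
Every eigenfunction satisfies ${\rm Re}\,\lambda\,(\cD h|h)+{\rm Re}\,(A\cD h|\cD h)=0$. By (A3) and \eqref{undamped}, zero is the only possible eigenvalue on the imaginary axis.

\step{4.} Let $\mathcal U$ be a finite-dimensional invariant subspace of $-A\cD$ on which all eigenvalues have positive real part. It lies in the range of $A$, hence in $N^\perp$. For $h\in\mathcal U$, the solution $h(t)$ with $h(0)=h$ tends to zero as $t\to-\infty$. Therefore
$$(\cD h|h)=-2\int_{-\infty}^0{\rm Re}\,(A\cD h(t)|\cD h(t))\,dt\le0 .$$
In the case of equality we have $h(t)=Ph(t)$ for all $t\le0$. If $h\neq0$, the span of this orbit then contains an eigenvector which violates \eqref{undamped}. So the form is negative definite on $\mathcal U$, and
\begin{equation}\label{upper}
\dim\mathcal U\le m(R).
\end{equation}

\step{5.} For the reverse inequality we follow \cite[Section 4]{PSSW13}. Let $\lambda>0$ and $S_\lambda=I-\lambda(\lambda+A)^{-1}$. The eigenvalue problem $(\lambda+A)h=AKh$ is equivalent to $h=S_\lambda Kh$. Its space of solutions is mapped by $K^{1/2}$ bijectively onto the kernel of
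$$B_\lambda=I-K^{1/2}S_\lambda K^{1/2}.$$
The range of $K^{1/2}$ consists of functions of $x$, so that ${\sf R}K^{1/2}=K^{1/2}=K^{1/2}{\sf R}$. Since $S_\lambda^*={\sf R}S_\lambda{\sf R}$ by (A1), the operator $B_\lambda$ is {\em self-adjoint}.

As $A$ is $m$-accretive, $\lambda(\lambda+A)^{-1}$ converges strongly to $I$ for $\lambda\to\infty$. By the mean ergodic theorem it converges strongly for $\lambda\to0$ to the orthogonal projection onto $\ker A$, which is $\Pi$. Because $K^{1/2}$ is compact, $B_\lambda$ extends to a norm continuous family on $[0,\infty]$, with
$$B_\infty=I,\qquad B_0=I-K^{1/2}(I-\Pi)K^{1/2}.$$
The operators $K^{1/2}(I-\Pi)K^{1/2}$ and $(I-\Pi)K(I-\Pi)$ have the same nonzero eigenvalues, with the same multiplicities. Hence $B_0$ has exactly $m(R)$ negative eigenvalues. The $m(R)$ lowest min-max values of $B_\lambda$ are continuous in $\lambda$, negative at $0$ and positive at $\infty$. Each of them has a zero, and so
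\begin{equation}\label{lower}
\sum_{\lambda>0}\dim\ker(\lambda+A\cD)\ge m(R).
\end{equation}
By Proposition \ref{index}, the same argument proves \eqref{lower} within the spherically symmetric functions. In view of \eqref{upper}, the right half-plane can carry no further eigenvectors and no Jordan chains.

\step{6.} Suppose that $R$ is not a turning point. Then $(I-\Pi)\cD$ is invertible on $N^\perp$, so $\ker A\cD=\{h:\cD h\in N\}$ is a complement of $N^\perp$. The range of $A\cD$ lies in $N^\perp$ and therefore meets the kernel only in $0$. We have now established the following theorem.

\begin{thm}\label{linear}
Let $m$ be the number of turning points in the open interval $(0,R)$. For every $\kappa>0$, the linearization $-A\cD$ at $F_*$ has the following properties.
\begin{itemize}
\item[(i)] It has exactly $m$ eigenvalues with positive real part, counted with algebraic multiplicity. In particular, a growing mode exists if and only if $R>R_1$.
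\item[(ii)] These eigenvalues are real and have no Jordan chains. Their eigenfunctions are spherically symmetric.
\item[(iii)] There is no eigenvalue $\lambda\ne0$ on the imaginary axis. If $R$ is not a turning point, then $0$ is an eigenvalue of multiplicity five without Jordan chains.
\end{itemize}
\end{thm}

\begin{rem}
The proof uses only (A1)--(A3), the symmetry of $L$, and $LP=0$. It therefore also covers the linearized Landau operator $L$, which describes encounters between stars, with $A$ realized as follows. This $L$ is self-adjoint and nonnegative, commutes with ${\sf R}$ and with rotations, is bounded from $\cV$ to $H$, and has the range of $P$ as its kernel. Its form domain $\cQ$ contains $C_c^\infty(\Omega\times\R^3)$ as a dense subset. Restrict $T$ to the functions in $\cQ\cap\dom T$ which are even in $v$. This is a densely defined and closable operator from the even part of $\cQ$ to the odd part of $\cQ'$; let $T_1$ be its closure. Define $\hat T$ as $T_1$ on even functions and as $-T_1'$ on odd functions. Then $\hat T$ is skew-adjoint from $\cQ$ to $\cQ'$, and it agrees with $T$ on $\cV$. Since $1+L$ is the Riesz isomorphism of $\cQ$, the operators $1+L\pm\hat T$ are bijective. Hence the part $A$ of $L+\hat T$ in $H$ satisfies (A1)--(A3).
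\end{rem}

\section{Nonlinear Stability of Isothermal Spheres}
\step{1.} We return to hard spheres and to real functions. Let $F$ be a solution and $F_\infty$ an equilibrium with the same values of ${\sf M},{\sf E},{\sf L}$, and assume \eqref{small}. Put
$$h=f/F_*,\qquad g=\cD h,\qquad k_\infty=F_\infty-F_*,\qquad k=F+F_\infty-2F_* .$$
The quantities $d$ and $d_j$ refer to $g$. Equality of the energies means that
$$\iint f\,(|v|^2+\phi_F+\phi_{F_\infty})\,dx\,dv=0 .$$
Together with the other two conservation laws, this gives
\begin{equation}\label{constraint}
\|\Pi h\|\le C\delta\|h\| .
\end{equation}
The equation for $f$ is
\begin{equation}\label{f}
D_tf=-F_*\,v\cdot\nabla\phi_f-F_*Lh+\nabla\phi_f\cdot\nabla_vk_\infty+Q(k,f).
\end{equation}
By Green's formula we may test it with any $\Psi\in\cV$, and we find
\begin{equation}\label{weak}
\langle\partial_th,\Psi\rangle=-(g|A^*\Psi)+O(\delta\|h\|\,|\Psi|_\cV).
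\end{equation}
The error consists of $\iint fE'\cdot\nabla_v\Psi\,dx\,dv$ and of the contributions of the last two terms in \eqref{f}. Since $A^*\Psi\perp N$, it follows that
\begin{equation}\label{dual}
|\partial_th|_{\cV'}\le C(d+\delta\|h\|).
\end{equation}

Next, the chain rule of Section \ref{transport} and the continuity equation yield
\begin{align*}
\frac d{dt}\|h\|^2&=\iint\big(2hD_tf+F_*h^2\,E'\cdot v\big)\,dx\,dv,\\
\frac d{dt}(Kh|h)&=-2\iint f\,v\cdot\nabla\phi_f\,dx\,dv .
\end{align*}
In the difference of these identities the first term of \eqref{f} cancels. We have $\sup_x\int\jv k^2F_*^{-1}dv\le C\delta^2$. So the Cauchy--Schwarz inequality for the collision invariant measure $|v-v_1|\mu(v)\mu(v_1)\,d\sigma\,dv_1\,dv$ gives
$$\Big|\iint h\,Q(k,f)\,dx\,dv\Big|\le C\delta\|\jv^{1/2}h\|^2 .$$
The terms with $E'$ and $k_\infty$ obey the same bound. By \eqref{gap} we conclude that, for small $\delta$,
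\begin{equation}\label{energy}
\frac d{dt}(\cD h|h)\le-c\,d_0^2+C\delta\|h\|^2 .
\end{equation}

\step{2.} We now modify the second variation so that its dissipation controls $d$. If $B$ is symmetric in $H$ and bounded from $H$ to $\cV$, then $\frac d{dt}(Bh|h)=2\langle\partial_th,Bh\rangle$, as one sees by mollifying in time. Since $\cD J_i=J_i$, and since $\cD$ is bounded on $\cV$, we obtain from \eqref{weak}, \eqref{dual} and Lemma \ref{moments}
$$
\frac d{dt}(g|J_ig)=\langle\partial_th,\,J_ig+\cD J_i^*g\rangle\ge d_i^2-Cd\sum_{j<i}d_j-C\delta\|h\|^2 .
$$
For small $\eta>0$ let $(\eta_0,\eta_1,\eta_2,\eta_3)=(1,\eta^4,\eta^6,\eta^7)$, and define
$$\Lambda(h)=(\cD h|h)-\sum_{i=1}^3\eta_i\,(\cD h|J_i\cD h).$$
For $j<i$ we have $\eta_i^2\le\eta\,\eta_j\eta_3$, and therefore
$$\eta_i\,d\,d_j\le\eta^{1/2}(\eta_3d^2+\eta_jd_j^2)\le C\eta^{1/2}\sum_{l=0}^3\eta_ld_l^2 .$$
So the mixed terms can be absorbed. Moreover, $J_i$ and $J_i^*$ vanish on $N$, whence $|(g|J_ig)|\le Cd^2$. With \eqref{energy} we arrive, for all small $\eta$, at
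\begin{equation}\label{lyapunov}
\frac d{dt}\Lambda(h)\le-c_\eta d^2+C\delta\|h\|^2,\qquad|\Lambda(h)-(\cD h|h)|\le C\eta^4d^2 .
\end{equation}
This holds for every $R$, regardless of the sign of the second variation.

\step{3.} Let $R<R_1$. We first select the limit equilibrium. For small $\xi=\xi_0+\xi_1\epsilon+\omega\cdot(x\times v)\in N$ and small $\varphi\in C(\bar\Omega)$, put
$$F_{\xi,\varphi}=F_*\exp\big(\xi-(1-\xi_1)\varphi\big).$$
This function and its $v$-gradient depend smoothly on $(\xi,\varphi)$ in the norm of $X$. Consider the map
$$(\xi,\varphi)\mapsto\big(\varphi+\phi_{F_*}-\phi_{F_{\xi,\varphi}},\ ({\sf M},{\sf E},{\sf L})(F_{\xi,\varphi})\big)\in C(\bar\Omega)\times\R^5 .$$
Its derivative at the origin is a Fredholm operator of index zero. If $(\xi,\varphi)$ lies in the kernel, then $h=\xi-\varphi$ satisfies $\varphi=-Kh$ and $h\in N^\perp$. Thus $\cD h=\xi\in N$ and $(\cD h|h)=0$. Proposition \ref{index} gives $h=0$, and then $(\xi,\varphi)=0$.

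By the inverse function theorem, each $F_0$ close to $F_*$ in $X$ determines a unique small pair $(\xi,\varphi)$ for which $F_\infty=F_{\xi,\varphi}$ has the potential $\phi_{F_*}+\varphi$ and the same ${\sf M},{\sf E},{\sf L}$ as $F_0$. Moreover,
$$|F_\infty-F_*|_X+|\nabla_v(F_\infty-F_*)|_X\le C|F_0-F_*|_X .$$
By uniqueness, $(\xi,\varphi)$ is invariant under all rotations which fix ${\sf L}(F_0)$. Hence either $\omega=0$, or $\varphi$ is symmetric about the axis $\omega$. In both cases $F_\infty$ is a stationary solution, that is, an equilibrium.

Let $F$ be a maximal solution with initial value $F_0$, and suppose that \eqref{small} holds on $[0,t_1]$. Proposition \ref{index} and \eqref{constraint} give
$$c\|h\|^2\le(\cD h|h)\le d\,\|h\|+C\delta\|h\|^2 .$$
We fix first $\eta$ and then $\delta$ small. Then $\Lambda(h)$ and $d^2$ are both equivalent to $\|h\|^2$, and \eqref{lyapunov} yields
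$$|f(t)|_1\le C\|h(t)\|\le Ce^{-\lambda t}\|h(0)\|\le Ce^{-\lambda t}|f(0)|_X$$
for some $\lambda\in(0,\lambda_0]$. By Proposition \ref{pointwise},
$$|F(t)-F_\infty|_X\le Ce^{-\lambda t}|F_0-F_*|_X,\qquad 0\le t\le t_1 .$$
If $|F_0-F_*|_X$ is small compared with $\delta$, this excludes an exit time. By Proposition \ref{local}(ii) the solution is global, and the estimate holds for all $t$.

\step{4.} Let $R>R_1$ and $F_\infty=F_*$. As $R$ may be a turning point, we use the functional
$$\tilde\Lambda(h)=\Lambda(h)+\theta(Kh|h),\qquad0<\theta<1 .$$
By Proposition \ref{index} and density, there is a bounded, spherically symmetric $h_0\in N^\perp$ with $(\cD h_0|h_0)<0$. Fix $\eta$ so small that $\Lambda(h_0)<0$, and that $|\Lambda(h)-(\cD h|h)|\le\frac12\|h\|^2$ for all $h$.

The self-adjoint operator $\cD_0=(I-\Pi)\cD(I-\Pi)$ is a compact perturbation of the identity. Its nonzero spectrum is therefore bounded away from $0$, and $|(\cD_0h|h)|\le C\|\cD_0h\|^2$. With \eqref{constraint} and \eqref{lyapunov} this gives
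$$|\Lambda(h)|\le Cd^2+C\delta\|h\|^2 .$$
Consider a time at which $\tilde\Lambda(h)\le0$. Then $\Lambda(h)\le0$, and so
\begin{equation}\label{cone}
\|h\|^2\le2(Kh|h).
\end{equation}
Since $\theta(Kh|h)\le|\Lambda(h)|$, we get $\theta\|h\|^2\le Cd^2$, provided $\delta$ is small compared with $\theta$. By \eqref{dual} we have $\frac d{dt}(Kh|h)\le C(d+\delta\|h\|)\|h\|$. Hence, at almost all such times,
$$\frac d{dt}\tilde\Lambda(h)\le-\big(c_\eta-C\theta^{1/2}-C\delta/\theta\big)d^2 .$$
We fix first $\theta$ and then $\delta$ so small that $\tilde\Lambda(h_0)<0$ and the bracket is positive. As $|\tilde\Lambda(h)|\le C\|h\|^2\le Cd^2/\theta$, there is $\lambda>0$ such that
\begin{equation}\label{chetaev}
\frac d{dt}\tilde\Lambda(h)\le\lambda\tilde\Lambda(h)\qquad\text{whenever }\tilde\Lambda(h)\le0 .
\end{equation}

Choose a bounded function $h_1=h_1(|v|)$ with $\int h_1\mu\,dv=0$ and $(h_1|\epsilon)=1$. For small $s>0$ let
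$$F_0^s=F_*\big(1+sh_0+\tfrac12s^2(Kh_0|h_0)\,h_1\big)\ge0 .$$
Then $F_0^s$ has the same ${\sf M},{\sf E},{\sf L}$ as $F_*$, because
$${\sf E}(F_*(1+h))-{\sf E}(F_*)=(h|\epsilon)-\tfrac12(Kh|h)\qquad\text{if }(h|1)=0 .$$
Let $F$ be a maximal solution starting at $F_0^s$. As long as \eqref{small} holds, \eqref{chetaev} gives
$$cs^2e^{\lambda t}\le-\tilde\Lambda(h(t))\le C\delta^2 .$$
So there is an exit time $t_*\le C|\log s|$. By Proposition \ref{pointwise},
$$\delta=|f(t_*)|_X\le Cs+C\sup_{t\le t_*}|f(t)|_1 .$$
Thus, for small $s$, we have $\|h(t)\|\ge c\delta$ at some time $t\le t_*$. Finally, \eqref{cone} and the bound $(Kh|h)\le|\rho_f|_1|\phi_f|_\infty\le C\delta|\rho_f|_1$ show that $|\rho_f(t)|_1\ge c\delta$.

\step{5.} The two preceding paragraphs prove our main result.

\begin{thm}\label{nonlinear}
Let $\kappa>0$, and let $F_*$ be the isothermal sphere \eqref{sphere} in the ball of radius $R$.
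\begin{itemize}
\item[(i)] Suppose $R<R_1$. There are $\delta_*,\lambda,C>0$ such that, for each $F_0\ge0$ with $|F_0-F_*|_X\le\delta_*$, problem \eqref{VPB} has a global solution. Every maximal solution is global and satisfies
$$|F(t)-F_\infty|_X\le Ce^{-\lambda t}|F_0-F_*|_X,\qquad|F_\infty-F_*|_X\le C|F_0-F_*|_X .$$
Here $F_\infty$ is an equilibrium with the mass, energy and angular momentum of $F_0$.
\item[(ii)] Suppose $R>R_1$. There are $\delta_*,C>0$ and, for all small $s>0$, spherically symmetric data $F_0^s\ge0$ with $|F_0^s-F_*|\le CsF_*$ and with the mass, energy and angular momentum of $F_*$, for which the following holds. Problem \eqref{VPB} has a solution with initial value $F_0^s$, and every maximal solution satisfies
$$|\rho_F(t)-\rho_*|_{L_1(\Omega)}\ge\delta_*\qquad\text{for some }t\le C|\log s| .$$
\end{itemize}
\end{thm}

\section{Qualitative Behaviour at the Critical Radius}
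For $R=R_1$ there is no growing mode, and the second variation does not decide stability. Here we use the entropy itself. The compactness argument is of the type employed in \cite{DD91}.

\begin{prop}\label{limit}
Let $R>0$, and let $\delta$ be small. Suppose that $F$ is a global solution with ${\sf L}=0$ and $|F(t)-F_*|_X\le\delta$ for all $t\ge0$. Then
$$4\pi R\,{\sf E}(F)/{\sf M}(F)^2={\sf e}(R')\qquad\text{for some $R'$ with }|R'-R|\le C\delta .$$
\end{prop}

\begin{proof}
For small $\eta>0$, the function $F^\eta=F+\eta F_*$ satisfies
$$D_tF^\eta=Q(F^\eta,F^\eta)+O(\eta\jv/w),\qquad|\log F^\eta|\le C(|\log\eta|+\jv^2).$$
Apply the chain rule to $F^\eta\log F^\eta$ and let $\eta\to0$. Fatou's lemma gives $\int_0^t\cP(F)\,ds\le\Phi(F(t))-\Phi(F_0)$, and the right-hand side is bounded in $t$.

As in the proof of Proposition \ref{local}, a subsequence of the translates $F(n+\cdot)$ converges weakly on $(0,1)$ to a solution $\hat F$. The velocity averages converge strongly, and the products $FF_1$ and $F'F_1'$ converge weakly. So $\hat F$ has the same ${\sf M},{\sf E},{\sf L}$ as $F$. Since $(a,b)\mapsto(a-b)\log(a/b)$ is convex, we have $\cP(\hat F)=0$ for almost all $t$. Thus $\hat F$ is a local Maxwellian \cite{Vi02},
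$$\log\hat F=\alpha(t,x)+b(t,x)\cdot v-\beta(t,x)|v|^2/2 .$$
Its moments are within $C\delta$ of those of $F_*$. Hence the coefficients are bounded, and $|\beta-1|\le C\delta$.

The chain rule gives $D_t\log\hat F=0$, where $D_t$ is now formed with the field of $\hat F$. Comparing powers of $v$, we get
$$\nabla\beta=0,\qquad2D(b)=\partial_t\beta\,I,\qquad\partial_tb+\nabla\alpha+\beta\nabla\phi_{\hat F}=0$$
in the sense of distributions. Next we test with $\varphi(t,x)\chi(|v|)$, where $\chi$ has compact support, $\int\chi\,dv=0$ and $\int|v|^2\chi\,dv\neq0$. The result is
$$\iint(2b\cdot\nabla\varphi-3\beta\,\partial_t\varphi)\,dx\,dt=0,\qquad\varphi\in C^1_c((0,1)\times\bar\Omega).$$
Choosing $\varphi=\varphi(t)$, we see that $\beta$ is constant. Then $b$ is a rigid motion tangent to the wall, so $b=\omega(t)\times x$. As $0=\omega\cdot{\sf L}=\beta^{-1}\int\rho_{\hat F}|b|^2dx$, we have $b=0$. For almost every fixed $t$ we conclude that $\hat F$ is a Maxwellian at rest, whose density $\rho$ is a constant multiple of $\exp(-\beta\phi_{\hat F})$.

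Let $O$ be a rotation and $n=(\rho-\rho\circ O)/\rho_*$. This function has vanishing spherical means, and the mean value theorem gives $|n|\le(1+C\delta)|Kn|$ pointwise. By \eqref{nonradial}, $n=0$ if $\delta$ is small. So $\rho$ is radial, and a change of units turns $\hat F$ into the sphere \eqref{sphere} of radius $R'=R(\beta\rho(0))^{1/2}$. This change does not affect the quantity $4\pi R\,{\sf E}/{\sf M}^2$.
\end{proof}

\begin{thm}\label{critical}
Let $\kappa>0$ and $R=R_1$. There are $\delta_*>0$ and spherically symmetric data $F_0\ge0$, arbitrarily close to $F_*$ in $X$, such that every maximal solution of \eqref{VPB} satisfies $|F(t)-F_*|_1\ge\delta_*$ at some time. Hence an isothermal sphere is stable in $X$ if and only if $R<R_1$.
\end{thm}

\begin{proof}
Take $F_0=F_*(1-sh_1)$, with $h_1$ as in Section 5 and $s>0$ small. This state has the mass of $F_*$, no angular momentum, and the energy ${\sf E}(F_*)-s$. Therefore $4\pi R\,{\sf E}(F_0)/{\sf M}(F_0)^2<{\sf e}(R_1)$. By Proposition \ref{index}, ${\sf e}$ has a local minimum at $R_1$. So for a small $\delta$, independent of $s$, Proposition \ref{limit} excludes the first alternative in Proposition \ref{local}(ii). Thus there is an exit time $t_*$. Proposition \ref{pointwise} with $F_\infty=F_*$ gives
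$$\delta\le Cs+C\sup_{t\le t_*}|F(t)-F_*|_1,$$
which proves the first assertion. The second one follows from it and from Theorem \ref{nonlinear}.
\end{proof}

\end{document}
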